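\documentclass[12pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\G}{\mathcal G}
\newcommand{\LL}{\mathcal L}
\newcommand{\tw}{\mathbin{\natural}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Gabor frames in higher dimensions\\ and generic lattices of prescribed volume}
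\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $g$ be a non-zero function on $\R^d$ such that $g$ and $\hat g$ decay
exponentially. We prove that the lattices over which $g$ generates a Gabor frame
form an open and dense subset of the lattices of volume less than one. If
$d\ge2$, they are even dense among the lattices of any prescribed rational
volume less than one, which is false for $d=1$. Thus, in every dimension, the
necessary density condition for Gabor frames is also sufficient outside a
nowhere dense set of lattices. The frames are obtained from rational lattices
by a small rotation and a small shear. In particular, a generic lattice, in the
sense of category, is a set of sampling for the Fock space on $\C^d$ if and only
if its volume is less than one.
\end{abstract}

\section{Introduction}

The Gabor system of a window $g\in L^2(\R^d)$ over a full rank lattice
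$\Lambda\subset\R^{2d}$ is the family
$\G(g,\Lambda)=\{\pi(\lambda)g\}_{\lambda\in\Lambda}$ of time-frequency shifts
$\pi(x,\xi)g(t)=e^{2\pi i\xi\cdot t}g(t-x)$. The \emph{frame set} of $g$ consists
of those $\Lambda$ for which $\G(g,\Lambda)$ is a frame for $L^2(\R^d)$. For a
well-localized window the frame set is open, and all its members satisfy the
density condition $\vol\Lambda<1$, where $\vol\Lambda=|\R^{2d}/\Lambda|$, see
\cite{FK,GK}. A central problem of Gabor analysis asks how far this condition is
from being sufficient \cite{Gmys}. Most of what is known concerns rectangular
lattices in dimension $d=1$ and windows with a special structure. This includes
the Gaussian \cite{Ly,SW}, totally positive functions \cite{GS,Grat,DGLST},
rational functions \cite{BKL}, certain compactly supported functions \cite{BK},
the first Hermite function \cite{FP,LST}, and polynomial multiples of the
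Gaussian \cite{Le}. Exceptions do occur. Lyubarskii and Nes \cite{LN} found that
a well-localized odd window on $\R$ never generates a frame when
$\vol\Lambda=1/2$.

In dimensions $d\ge2$ the problem is much less understood, even for the Gaussian,
see \cite{PR,GL,RUZ}. De Dios Pont, Liehr, and Taylor \cite{DLT} exhibited
lattices of volume less than one over which no well-localized window generates a
frame. The existence of \emph{some} good window for a given lattice is treated by
Caragea and Pfander \cite{CP}. For a \emph{given} window, the closest result that
we know of is due to Luef and Wang \cite{LW}, see also \cite{LTW}. They asked
whether the volume alone decides the frame property of the Gaussian for almost
every lattice, and they showed by methods of K\"ahler geometry that almost every
lattice with $\vol\Lambda<d!/d^d$ yields a Gaussian frame. The gap between this
bound and the necessary condition grows exponentially with $d$.

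The purpose of this paper is to close the gap for lattices that are generic in
the topological sense, and to do so for every window in the following class.

\begin{definition}\label{def:exp}
Let $\varphi(t)=2^{d/4}e^{-\pi|t|^2}$. A function $g\in L^2(\R^d)$ is
\emph{exponentially localized} if there are $C,a>0$ such that
\begin{equation}\label{eq:exp}
|\langle g,\pi(\lambda)\varphi\rangle|\le Ce^{-a|\lambda|}
\qquad\text{for all }\lambda\in\R^{2d}.
\end{equation}
\end{definition}

If $g$ and $\hat g$ decay exponentially, then the left-hand side of
\eqref{eq:exp} decays exponentially both in $x$ and in $\xi$, so $g$ is
exponentially localized. Examples are Gaussians, Hermite functions, hyperbolic
secants, and all finite linear combinations of their time-frequency shifts.

Our main result, Theorem~\ref{thm:main}, says that the frame set of every non-zero
exponentially localized window is dense among the lattices of volume less than
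one. No positivity, symmetry, or product structure of $g$ is required. When
$d\ge2$ the approximation can be carried out without changing the volume,
provided that the volume is rational. Hence, the Lyubarskii--Nes phenomenon, in
which all lattices of one rational volume fail at once, is confined to $d=1$ for
these windows.

The proof starts from a rational lattice, where the frame property amounts to the
injectivity of an analytic matrix function, in the spirit of Zibulski and Zeevi
\cite{ZZ}. We first show that, after almost any rotation of the lattice, this
matrix loses rank only in complex codimension at least two. For this we continue
the rotation parameter into the unit disc, where the window becomes close to a
Gaussian, and we apply the Ronkin function and the order map of Forsberg, Passare,
and Tsikh \cite{FPT}. We then show that a small shear of the lattice removes a
singular set of codimension two. Here the size of the shear plays the role of
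Planck's constant, as the distance to a rational flux does in the work of Helffer
and Sj\"ostrand \cite{HS}, and the mechanism is an elementary case of the
involutivity of characteristic varieties \cite{Ga}. Finally, a dense set of
starting lattices is supplied by Moore's ergodicity theorem.

\section{The symbol of a Gabor system}\label{sec:symbol}

In this section we transfer the problem to Riesz sequences in the Fock space, and
we attach a matrix function to each rational lattice. Throughout, $n=2d$. The
space of lattices $\mathrm{GL}(n,\R)/\mathrm{GL}(n,\Z)$ carries the quotient
topology, and $\LL_t$ is the subspace of lattices of volume $t$.

\subsection{Duality and the Fock space}

We identify $(x,\xi)\in\R^{2d}$ with $x-i\xi\in\C^d$. We write
$w\cdot w'=\sum_j w_jw'_j$ and $\sigma(w,w')=\im(w\cdot\overline{w'})$. The
adjoint of a lattice $\Lambda$ is
$\Lambda^\circ=\{w:\sigma(w,\Lambda)\subset\Z\}$. The map
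$\Lambda\mapsto\Lambda^\circ$ is a homeomorphism of the space of lattices that
takes $\LL_t$ onto $\LL_{1/t}$. Exponentially localized functions belong to the
modulation space $M^1$, so the following known results apply to them. For (i) and
(ii) see \cite{GK,FK}. Part (iii) follows from \cite{Ly,SW} by taking tensor
products and using (i).

\begin{theorem}\label{thm:known}
Let $g$ be exponentially localized.
\begin{enumerate}[(i)]
\item $\G(g,\Lambda)$ is a Bessel sequence for every lattice $\Lambda$. It is a
frame if and only if $\G(g,\Lambda^\circ)$ is a Riesz sequence.
\item The frame set of $g$ is open, and it is contained in $\{\vol\Lambda<1\}$.
\item $\G(\varphi,s\Z^{2d})$ is a Riesz sequence for every $s>1$.
\end{enumerate}
\end{theorem}

The Bargmann transform \cite[Section 3.4]{Gbook} maps $L^2(\R^d)$ unitarily onto
the Fock space of entire functions on $\C^d$ with
$\|F\|^2=\int|F(\zeta)|^2e^{-\pi|\zeta|^2}d\zeta<\infty$. It takes $\varphi$ to the
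constant function $1$. Up to unimodular factors, it takes the time-frequency shifts
to the unitary operators
\[
\rho(w)F(\zeta)=e^{\pi\zeta\cdot\bar w-\pi|w|^2/2}F(\zeta-w),
\]
which satisfy
\begin{equation}\label{eq:weyl}
\rho(w)\rho(w')=e^{-\pi i\sigma(w,w')}\rho(w+w'),
\qquad
\langle F,\rho(w)1\rangle=F(w)e^{-\pi|w|^2/2}.
\end{equation}
We write $\G(F,L)=\{\rho(\mu)F\}_{\mu\in L}$. Condition \eqref{eq:exp} takes the form
\begin{equation}\label{eq:expF}
|F(\zeta)|\le Ce^{\pi|\zeta|^2/2-a|\zeta|},
\end{equation}
and we call such $F$ exponentially localized as well.

Let $\D$ be the open unit disc. For $z\in\overline\D$ put $F_z(\zeta)=F(z\zeta)$.
If $|z|=1$, then $F\mapsto F_z$ is unitary and
$\rho(\mu)F_z=(\rho(z\mu)F)_z$. Thus, for $|z|=1$,
\begin{equation}\label{eq:rot}
\G(F_z,L)\text{ is a Riesz sequence}\iff\G(F,zL)\text{ is a Riesz sequence}.
\end{equation}

\subsection{Twisted convolution and the singular set}

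Let $L=M\Z^n$, where $M:\R^n\to\C^d$ is a real linear isomorphism, and let
$\Theta(k,l)=\sigma(Mk,Ml)$. The twisted convolution of sequences on $\Z^n$ is
\[
(a\tw c)_m=\sum_{k+l=m}e^{\pi i\Theta(k,l)}a_kc_l .
\]
It is associative, its unit is $\delta_0$, and
$\|a\tw c\|_2\le\|a\|_1\|c\|_2$.

Fix $K\in\N$ so large that $\G(1,\Gamma)$ is a frame for $\Gamma=K^{-1}L$. This is
possible by Theorem~\ref{thm:known}(i), since the Gram matrix of
$\G(1,KL^\circ)$ tends to the identity as $K\to\infty$. Because the operators
$\rho(\alpha)$ are unitary, we have
\begin{equation}\label{eq:samp}
\sum_{\zeta\in\Gamma+\alpha}|H(\zeta)|^2e^{-\pi|\zeta|^2}\asymp\|H\|^2
\end{equation}
for all $H$ in the Fock space and all $\alpha\in\C^d$. Let $w_1,\dots,w_J$
represent the cosets of $L$ in $\Gamma$. To an exponentially localized $F$ we
associate the sequences
\begin{equation}\label{eq:a}
a^j_k=\langle\rho(-Mk)F,\rho(w_j)1\rangle,\qquad k\in\Z^n,\ 1\le j\le J.
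\end{equation}
They decay exponentially, since $|a^j_k|=|F(w_j+Mk)|e^{-\pi|w_j+Mk|^2/2}$. By
\eqref{eq:weyl},
\begin{equation}\label{eq:test}
\sum_{l\in\Z^n}c_l\,\langle\rho(Ml)F,\rho(Mm)\rho(w_j)1\rangle=(a^j\tw c)_m .
\end{equation}

We call $L$ \emph{rational} if $\Theta(\Z^n,\Z^n)\subset\Q$. In this case choose
$q\in\N$ with $q\Theta(\Z^n,\Z^n)\subset2\Z$, and identify the space of
$q\Z^n$-periodic sequences with $\C^r$, $r=q^n$. The operators
$W_kp=\delta_k\tw p$ are unitary on this space, and
\begin{equation}\label{eq:W}
W_kW_l=e^{\pi i\Theta(k,l)}W_{k+l}.
\end{equation}

\begin{definition}
Let $L$ be rational. The \emph{symbol} of $F$ is the $Jr\times r$ matrix function
$\Phi$ whose blocks are
\[
\Phi^j(\omega)=\sum_{k\in\Z^n}a^j_k\,e^{2\pi ik\cdot\omega}\,W_k,
\qquad 1\le j\le J.
\]
It is holomorphic and $\Z^n$-periodic in a tube
$\mathcal S=\{\omega\in\C^n:|\im\omega|<\varepsilon\}$. The \emph{singular set}
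consists of those $\omega$ for which $\Phi(\omega)$ is not injective. Equivalently,
it is the common zero set of the $r\times r$ minors of $\Phi$.
\end{definition}

If $p\in\C^r$ and $c_l=p_le^{-2\pi il\cdot\omega}$, then
\begin{equation}\label{eq:bloch}
(a^j\tw c)_m=e^{-2\pi im\cdot\omega}\,(\Phi^j(\omega)p)_m .
\end{equation}

Let $\Phi_z$ be the symbol of $F_z$. By \eqref{eq:expF},
\[
|F_z(\zeta)|e^{-\pi|\zeta|^2/2}\le C\exp\bigl(-\tfrac\pi2(1-|z|^2)|\zeta|^2-a|z||\zeta|\bigr).
\]
Therefore, $(z,\omega)\mapsto\Phi_z(\omega)$ is holomorphic on $\D\times\C^n$, and
for one fixed tube $\mathcal S$ the defining series converges uniformly on
$\overline\D\times\mathcal S$. We write $V_z$ for the singular set of $\Phi_z$. It is
taken in $\C^n$ if $|z|<1$, and in $\mathcal S$ if $|z|=1$.

\section{Rotations and the singular set}\label{sec:rot}

In this section we show that almost every rotation frees the singular set of
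hypersurfaces. The hypotheses of the following theorem are in force until the end
of the section. Upper bounds on dimensions always allow the empty set.

\begin{theorem}\label{thm:rot}
Let $L$ be a rational lattice such that $\G(1,L)$ is a Riesz sequence, and let
$F\ne0$ be exponentially localized. Then $\dim V_z\le n-2$ for almost every $z$ on
the unit circle.
\end{theorem}

\subsection{Tori that avoid the singular set}

Our first lemma provides many points near which $F$ is controlled by an exponential
function.

\begin{lemma}\label{lem:max}
For each $y\in\C^d$ there is $x=x(y)\in\C^d$ such that $F(x)\ne0$ and the function
\[
G(\zeta)=e^{-2\pi\zeta\cdot\overline{(x-y)}}\,F(x+\zeta)/F(x)
\]
satisfies $G(0)=1$ and $|G(\zeta)|\le e^{\pi|\zeta|^2}$. For each $0<\kappa<1$, the
convex hull of the points $(1-\kappa)x(y)+\kappa y$, $y\in\C^d$, is all of $\C^d$.
\end{lemma}

\begin{proof}
By \eqref{eq:expF}, the function $|F(\zeta)|e^{-\pi|\zeta-y|^2}$ attains a positive
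maximum at some point $x$. Comparing its values at $x+\zeta$ and $x$ gives the bound
on $G$.

Fix $x_*$ with $F(x_*)\ne0$. Let $e$ be a unit vector, $y=te$ with $t>0$, and
$x=x(y)$. Maximality gives
\[
\log|F(x)|-\pi|x|^2+2\pi t\re(x\cdot\bar e)\ge
\log|F(x_*)|-\pi|x_*|^2+2\pi t\re(x_*\cdot\bar e).
\]
Since $\log|F(x)|-\pi|x|^2$ is bounded above, $\re(x\cdot\bar e)$ stays bounded below
as $t\to\infty$. Hence $\re\bigl(((1-\kappa)x+\kappa y)\cdot\bar e\bigr)\to\infty$.
The convex hull is therefore contained in no half-space, so it equals $\C^d$.
\end{proof}

Define a real linear isomorphism $\eta:\C^d\to\R^n$ by
\[
2\,l\cdot\eta(w)=\re(w\cdot\overline{Ml})\qquad\text{for }l\in\R^n.
\]
For $0<s\le1/4$ let $B_s=\{(1-2s^2)x(y)+2s^2y:y\in\C^d\}$. By
Lemma~\ref{lem:max}, the convex hull of $B_s$ is $\C^d$.

\begin{lemma}\label{lem:tori}
There is $s_0\in(0,1/4]$ with the following property. If $0<|z|=s<s_0$ and
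$b\in B_s$, then $V_z$ contains no point with $\im\omega=\eta(-b/z)$.
\end{lemma}

\begin{proof}
Let $G$ be any entire function with $G(0)=1$ and $|G(\zeta)|\le e^{\pi|\zeta|^2}$. The
Schwarz lemma gives $|G(\zeta)-1|\le C|\zeta|e^{\pi|\zeta|^2}$. Thus, for
$|z|\le1/4$,
\[
|\rho(\mu)(G_z-1)(\zeta)|\,e^{-\pi|\zeta|^2/2}\le C'|z|\,e^{-\pi|\zeta-\mu|^2/4}
\]
with an absolute constant $C'$. By the Cauchy--Schwarz inequality,
$\|\sum_lc_l\rho(Ml)(G_z-1)\|\le C_L|z|\,\|c\|_2$. Since $\G(1,L)$ is a Riesz
sequence, there is $s_0\in(0,1/4]$ such that $\G(G_z,L)$ is a Riesz sequence for all
such $G$ and all $|z|<s_0$.

Now let $b=(1-2s^2)x+2s^2y$, with $x$ and $G$ as in Lemma~\ref{lem:max}. Put
\[
\alpha=-x/z,\qquad\beta=2z\,\overline{(x-y)},\qquad
\chi(\mu)=e^{\pi(\alpha\cdot\bar\mu+\beta\cdot\mu)}.
\]
Then $F_z(\zeta-\alpha)=F(x)e^{\pi\beta\cdot\zeta}G_z(\zeta)$, and consequently
\begin{equation}\label{eq:twist}
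\chi(\mu)\,\rho(\mu)F_z(\zeta)=F(x)\,e^{\pi\beta\cdot(\zeta+\alpha)}\,
(\rho(\mu)G_z)(\zeta+\alpha).
\end{equation}
Moreover, $\alpha+\bar\beta=-b/z$, so that $|\chi(Ml)|=e^{2\pi l\cdot\eta(-b/z)}$.

Suppose that $\im\omega=\eta(-b/z)$ and $\Phi_z(\omega)p=0$ with $p\ne0$. We can write
$p_le^{-2\pi il\cdot\omega}=c_l\chi(Ml)$, where $|c_l|=|p_l|$. By \eqref{eq:test} and
\eqref{eq:bloch}, the absolutely convergent series
$\sum_lc_l\chi(Ml)\rho(Ml)F_z(\zeta)$ vanishes for $\zeta\in\Gamma$. By
\eqref{eq:twist},
\begin{equation}\label{eq:vanish}
\sum_{l\in\Z^n}c_l\,\rho(Ml)G_z(\zeta)=0\qquad\text{for }\zeta\in\Gamma+\alpha .
\end{equation}
Let $H_R=\sum_{|l|\le R}c_l\rho(Ml)G_z$. Since $|c|$ is periodic and non-zero, the
lower Riesz bound gives $\|H_R\|^2\gtrsim R^n$ for large $R$. On the other hand, let
$\Sigma_R$ be the boundary of the ellipsoid $M\{|l|\le R\}$. For
$\zeta\in\Gamma+\alpha$ we have
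\[
|H_R(\zeta)|e^{-\pi|\zeta|^2/2}\lesssim e^{-\pi\operatorname{dist}(\zeta,\Sigma_R)^2/8}.
\]
Outside the ellipsoid this follows from the definition of $H_R$. Inside, it follows
because $-H_R(\zeta)$ is the sum over $|l|>R$ by \eqref{eq:vanish}. Now
\eqref{eq:samp} yields $\|H_R\|^2\lesssim R^{n-1}$, which is a contradiction.
\end{proof}

\subsection{Absence of hypersurfaces}

We shall use a classical lemma of Hartogs type. Its short proof is included.

\begin{lemma}\label{lem:hartogs}
Let $f$ be holomorphic on $\D\times\C^n$, and suppose that $f$ has no zeros in
$\Delta\times\C^n$ for some closed disc $\Delta\subset\D$. If $f(z_1,0)\ne0$, then
$f(z_1,\cdot)$ has no zeros.
\end{lemma}

\begin{proof}
The set $\{z\in\D:f(z,0)\ne0\}$ is connected. Choose a relatively compact subdomain
$\Omega$ of it that contains $\Delta$ and $z_1$. Given $\omega\in\C^n$, expand
$1/f(z,t\omega)=\sum_kc_k(z)t^k$. Cauchy's estimates give $|c_k|\le C\delta^{-k}$ on
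$\Omega$ for some $\delta>0$, and $|c_k|\le C_RR^{-k}$ on $\Delta$ for every $R$. By the
two constants theorem there is $\gamma\in(0,1]$, independent of $k$ and $R$, with
$|c_k(z_1)|\le C'_R(\delta^{1-\gamma}R^\gamma)^{-k}$. Hence $\sum_kc_k(z_1)t^k$ is
entire. Its product with $f(z_1,t\omega)$ is $1$, so $f(z_1,\omega)\ne0$.
\end{proof}

The next lemma is the heart of the matter. When $z$ travels to $-z$ along a circle, the
tori of Lemma~\ref{lem:tori} are reflected in the origin, whereas winding numbers on
them cannot change. Convexity leaves no room for a hypersurface between them.

\begin{lemma}\label{lem:interior}
We have $\dim V_z\le n-2$ for all but countably many $z\in\D$.
\end{lemma}

\begin{proof}
Consider the Stein manifold $X=\D\times(\C^n/\Z^n)$ and its analytic subset
$V=\{(z,\omega):\omega\in V_z\}$. By Lemma~\ref{lem:tori}, $V\ne X$. Let $Y$ be the
union of the irreducible components of $V$ of codimension one. The line bundle of $Y$
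is trivial over any one of the tori $\{z\}\times\{\im\omega=\eta(-b/z)\}$ from
Lemma~\ref{lem:tori}, and such a torus is a deformation retract of $X$. Hence the Chern
class of $Y$ vanishes. By the solution of the second Cousin problem \cite{Ho}, $Y$ is
the zero set of a holomorphic function $f$ on $X$.

Fix $0<s<s_0$. For $|z|=s$ we have $f(z,\cdot)\not\equiv0$, and the Ronkin function
\[
N_z(y)=\int_{[0,1]^n}\log|f(z,x+iy)|\,dx,\qquad y\in\R^n,
\]
is finite and convex, because $\log|f(z,\cdot)|$ is plurisubharmonic. Let $b\in B_s$
and $y_b(z)=\eta(-b/z)$. The function $f(z,\cdot)$ has no zeros near the torus
$\im\omega=y_b(z)$. There it equals $e^{2\pi i\nu_b\cdot\omega+\psi(\omega)}$, where
$\psi$ is holomorphic and periodic, and $\nu_b\in\Z^n$ is the vector of winding
numbers. By continuity, $\nu_b$ does not depend on $z$ in the circle $|z|=s$. The mean
of $\psi(x+iy)$ over $x$ does not depend on $y$. Thus, near $y_b(z)$ the function $N_z$
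coincides with an affine function $\ell_{z,b}$ with gradient $-2\pi\nu_b$. By convexity,
$\ell_{z,b}\le N_z$ on $\R^n$.

Let $b,b'\in B_s$, and write $y=y_b(z)$, $y'=y_{b'}(z)$. Then
\begin{equation}\label{eq:mono}
\bigl(N_z(y')-\ell_{z,b}(y')\bigr)+\bigl(N_z(y)-\ell_{z,b'}(y)\bigr)
=2\pi(\nu_{b'}-\nu_b)\cdot(y-y').
\end{equation}
Both terms on the left are non-negative for every $z$ in the circle. The right-hand
side changes sign when $z$ is replaced by $-z$. Hence both terms vanish. So
$\ell_{z,b}$ supports $N_z$ at $y'$, and therefore $\ell_{z,b}=\ell_{z,b'}$. Call this
common function $\ell_z$. The convex function $N_z-\ell_z\ge0$ vanishes at all the
points $y_b(z)$, whose convex hull is $\R^n$. We conclude that $N_z$ is affine.

The Laplacian of $\log|f(z,\cdot)|$ is a positive measure on $\C^n/\Z^n$. Its
push-forward under $\omega\mapsto\im\omega$ is the Laplacian of $N_z$, which is zero.
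Thus $\log|f(z,\cdot)|$ is harmonic, and $f(z,\cdot)$ has no zeros. This holds whenever
$0<|z|<s_0$. By Lemma~\ref{lem:hartogs}, $Y$ lies over the countable set
$\{z:f(z,0)=0\}$.

The other irreducible components of $V$ are countable in number and have dimension at
most $n-1$. Each of them either lies over a single $z$, or meets every fiber
$\{z\}\times(\C^n/\Z^n)$ in a set of dimension at most $n-2$. The lemma follows.
\end{proof}

It remains to pass from the disc to its boundary.

\begin{proof}[Proof of Theorem~\ref{thm:rot}]
Let $P_I(z,\omega)$ be the $r\times r$ minors of $\Phi_z(\omega)$. One of them, say $P$,
does not vanish identically on $\D\times\mathcal S$. By the F.~and M.~Riesz uniqueness
theorem, $P(z,\cdot)\not\equiv0$ for almost every $z\in\partial\D$. Let $E$ be the set of
those $z\in\partial\D$ for which $P(z,\cdot)\not\equiv0$ and $\dim V_z=n-1$. Assume towards
a contradiction that $E$ is not a null set.

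Let $z\in E$. An $(n-1)$-dimensional component of $V_z$ is a component of the zero set of
$P(z,\cdot)$. Hence there is a point near which this zero set is a smooth hypersurface
contained in $V_z$. After a permutation of coordinates, write
$\omega=(\omega',t)\in\C^{n-1}\times\C$ with the $t$-axis transversal to the hypersurface.
We find a closed polydisc $\Delta'\times\Delta\subset\mathcal S$ with rational center and
radii such that
\begin{enumerate}[(a)]
\item $P(z,\cdot)$ has no zeros in $\Delta'\times\partial\Delta$,
\item $V_z$ meets $\{\omega'\}\times\Delta$ for every $\omega'\in\Delta'$.
\end{enumerate}
There are countably many choices, so one of them serves for all $z$ in a non-null set
$E'\subset E$. Choose $z_0\in E'$ such that each neighborhood of $z_0$ meets $E'$ in a
non-null set. If $\Omega$ is the intersection of $\D$ with a small disc centered at $z_0$,
then (a) holds for all $z\in\overline\Omega$. For such $z$, for $\omega'\in\Delta'$, and for
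complex numbers $c=(c_I)$, define
\[
R(z,\omega',c)=\prod_{t\in\Delta,\ P(z,\omega',t)=0}\ \sum_Ic_IP_I(z,\omega',t),
\]
where zeros are repeated according to multiplicity. The power sums of the factors are
contour integrals over $\partial\Delta$. Hence $R(\cdot,\omega',c)$ is continuous on
$\overline\Omega$ and holomorphic in $\Omega$. By (b) it vanishes on
$E'\cap\overline\Omega$. By the Riesz theorem it vanishes identically.

For fixed $z\in\Omega$ and $\omega'\in\Delta'$, the function $R$ is a product of linear
forms in $c$, so one of these forms is zero. This means that (b) holds for every
$z\in\Omega$. Then $\dim V_z\ge n-1$ for every $z\in\Omega$, which contradicts
Lemma~\ref{lem:interior}.
\end{proof}

\section{Shears of rational lattices}\label{sec:shear}

In this section we show that a singular set of codimension two is no obstacle to the
Riesz property once the lattice is suitably perturbed.

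Let $L=M\Z^n$ be rational, and let $u,v\in\R^n$ be linearly independent. Define
$u',v'\in\R^n$ by $\Theta(u',l)=u\cdot l$ and $\Theta(v',l)=v\cdot l$. Then
$\tau(u,v)=\Theta(u',v')$ is a non-degenerate alternating form. For $h\in\R$ put
$T_hk=k+h(u\cdot k)v'$. A direct calculation gives
\begin{equation}\label{eq:shear}
\Theta(T_hk,T_hl)=\Theta(k,l)+hB(k,l),\qquad\det T_h=1+h\tau(u,v),
\end{equation}
where $B(k,l)=(u\cdot k)(v\cdot l)-(v\cdot k)(u\cdot l)$.

\begin{theorem}\label{thm:shear}
Let $L=M\Z^n$ be a rational lattice, and let $F$ be exponentially localized. Suppose
that the singular set of the symbol of $F$ in some tube $\mathcal S$ has dimension at most
$n-2$. Then $u$ and $v$ can be chosen so that $\G(F,MT_h\Z^n)$ is a Riesz sequence for all
sufficiently small $h\ne0$. If $d\ge2$, then we can also arrange that $\det T_h=1$.
\end{theorem}

The proof rests on two lemmas. The first one selects $u$ and $v$. It is a variant for
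isotropic planes of the theorem of Koopman and Brown \cite{KB} on regular directions. We
need two standard facts about a holomorphic map defined on an analytic set, see
\cite[Chapter V]{Lo}. The points that are not isolated in their fiber form an analytic
set. If the map has rank at most $k$ at all regular points, then its image is contained
in a countable union of complex submanifolds of dimension at most $k$.

\begin{lemma}\label{lem:plane}
Let $n\ge4$, and let $V$ be an analytic subset of an open set in $\C^n$ with
$\dim V\le n-2$. Then there are linearly independent $u,v\in\R^n$ with $\tau(u,v)=0$ such
that $V\cap(\omega+\C u+\C v)$ is discrete for every $\omega\in\C^n$.
\end{lemma}

\begin{proof}
Extend $\tau$ bilinearly to $\C^n$. Choose a real basis with $\tau(e_1,e_2)=0$, and write
the points of $\C^n$ as $(s,t,y)$ with $y\in\C^{n-2}$. For $a,b\in\C^{n-2}$ let
$\Pi_{a,b}$ be the plane spanned by $e_1+a$ and $e_2+b$, and let
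\[
Q=\{(a,b):\tau(e_1+a,e_2+b)=0\}.
\]
For $(a,b)\in Q$, the functionals $\tau(\cdot,e_2+b)$ and $\tau(e_1+a,\cdot)$ are linearly
independent and vanish on $\Pi_{a,b}$. Hence their restrictions $\lambda$ and $\mu$ to the
complement $\C^{n-2}$ are linearly independent. So $Q$ is a complex manifold with tangent
space
\[
T=\{(\dot a,\dot b):\lambda(\dot a)+\mu(\dot b)=0\}.
\]
Observe that
\begin{equation}\label{eq:onto}
T\to\C^{n-2},\quad(\dot a,\dot b)\mapsto s\dot a+t\dot b,
\qquad\text{is onto for }(s,t)\ne(0,0).
\end{equation}
Indeed, if a functional $\kappa\ne0$ annihilated the range, then $(s\kappa,t\kappa)$ would
be a non-zero multiple of $(\lambda,\mu)$.

Define $\psi:V\times Q\to\C^{n-2}\times Q$ by $\psi(s,t,y,a,b)=(y-sa-tb,a,b)$. Its fibers
are the intersections of $V$ with the translates of the planes $\Pi_{a,b}$. Let $Z$ be the
analytic set of points that are not isolated in their fiber. It is a union of positive
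dimensional components of fibers, so no point is isolated in its fiber of $\psi|_Z$ either.

We claim that the projection $Z\to Q$ is not a submersion at any regular point of $Z$.
Otherwise it is a submersion at a regular point near which $\psi|_Z$ has constant rank. A
neighborhood of this point is mapped submersively by $\psi$ onto a manifold $Z'$, the
projection $Z'\to Q$ is a submersion, and the fiber $C$ of $\psi|_Z$ through the point is a
manifold of positive dimension. Choose a linear map $\gamma:T\to\C^{n-2}$ whose graph is
tangent to $Z'$ at the point $\psi(C)$, and put
\[
A_{s,t}(\dot a,\dot b)=s\dot a+t\dot b+\gamma(\dot a,\dot b).
\]
The set of $(s,t)\in\C^2$ for which $A_{s,t}:T\to\C^{n-2}$ is not onto is algebraic. By
\eqref{eq:onto} it is bounded, and hence finite. Since $(s,t)$ separates the points of $C$,
we can pick a point of $C$ at which $A_{s,t}$ is onto. At this point every
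$(\dot a,\dot b)\in T$ lifts to a tangent vector $(\dot s,\dot t,\dot y,\dot a,\dot b)$ of
$Z$ with
\[
\dot y-\dot sa-\dot tb=A_{s,t}(\dot a,\dot b).
\]
Thus the range of the differential of the projection $Z\to\C^n$ maps onto
$\C^n/\Pi_{a,b}$. It also contains the tangent space of $C$, which is a non-zero subspace of
$\Pi_{a,b}$. So this projection has rank at least $n-1$. This is impossible, because its image
lies in $V$. The claim is proved.

It follows that the projection of $Z$ to $Q$ is contained in a countable union of complex
submanifolds of positive codimension. The real points of $Q$ form a non-empty totally real
submanifold of maximal dimension, and each of those submanifolds meets it in a null set. Take
a real point $(a,b)\in Q$ outside their union, and let $u=e_1+a$, $v=e_2+b$.
\end{proof}

The second lemma inverts the symbol in an algebra of formal power series. Given $u$ and $v$,
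the Moyal product of two functions of $\omega$ is
\[
f\star g=\sum_{j\ge0}\frac1{j!}\Bigl(\frac h{4\pi i}\Bigr)^j
(\partial_u\otimes\partial_v-\partial_v\otimes\partial_u)^j(f\otimes g)\Big|_{\text{diagonal}}.
\]
It extends to an associative product of formal power series in $h$ whose coefficients are
smooth matrix functions, or germs of holomorphic ones. For the exponentials
$e_k(\omega)=e^{2\pi ik\cdot\omega}$ we have
\begin{equation}\label{eq:moyal}
e_k\star e_l=e^{\pi ihB(k,l)}e_{k+l}.
\end{equation}

\begin{lemma}\label{lem:formal}
Let $\widetilde\Phi=\sum_{i\ge0}h^i\Phi^{(i)}$ be a formal series of $\Z^n$-periodic
$m\times r$ matrix functions that are holomorphic near $\R^n$. Let $V$ be the set where
$\Phi^{(0)}$ is not injective, and suppose that $V\cap(\omega_0+\C u+\C v)$ is discrete for
every $\omega_0\in\R^n$. Then there are $N\ge0$ and a polynomial $\Psi$ in $h$, whose
coefficients are smooth $r\times m$ matrix functions on $\T^n=\R^n/\Z^n$, such that
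\begin{equation}\label{eq:formal}
\Psi\star\widetilde\Phi\equiv h^NI_r\pmod{h^{N+1}}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $\omega_0\in\R^n$. Use the coordinates $\omega=\omega_0+su+tv+y$, where $y$ ranges over a
complement of $\C u+\C v$. Let $\mathcal O=\C\{s,t,y\}$ be the ring of holomorphic germs at
$\omega_0$, and let $\mathcal A=\mathcal O[[h]]$ with the product $\star$. The subring
$\mathcal R=\C\{y\}[[h]]$ is central, and it acts by ordinary multiplication. Consider the left
$\mathcal A$-module of row vectors
\[
\mathcal M=\mathcal A^r/(\mathcal A^m\star\widetilde\Phi).
\]

We first show that $\mathcal M$ is finitely generated over $\mathcal R$. Let
$\mathcal I\subset\mathcal O$ be the ideal of $r\times r$ minors of $\Phi^{(0)}$. By Cramer's
rule it annihilates $\mathcal O^r/\mathcal O^m\Phi^{(0)}$. Near $\omega_0$, the zero set of
$\mathcal I$ meets the plane $y=0$ in at most the point $\omega_0$. By the Nullstellensatz and
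the Weierstrass finiteness theorem \cite{GR}, $\mathcal O/\mathcal I$ is a finitely generated
$\C\{y\}$-module. Hence so is $\mathcal O^r/\mathcal O^m\Phi^{(0)}$. Let
$f_1,\dots,f_k\in\mathcal O^r$ represent generators. Every $f\in\mathcal A^r$ can then be
written as
\[
f=\sum_ic_if_i+\psi\star\widetilde\Phi+hf',
\qquad c_i\in\C\{y\},\ \psi\in\mathcal O^m,\ f'\in\mathcal A^r.
\]
Applying this to $f'$, iterating, and summing the resulting formal series, we see that
$f_1,\dots,f_k$ generate $\mathcal M$ over $\mathcal R$.

Next we show that a power of $h$ annihilates $\mathcal M$. If not, then some prime ideal
$\mathfrak p$ of $\mathcal R$ contains the annihilator of $\mathcal M$ but does not contain $h$.
Let $\mathbb K$ be the fraction field of $\mathcal R/\mathfrak p$, which contains $\C$. By
Nakayama's lemma, the finite dimensional space $\mathcal M\otimes_{\mathcal R}\mathbb K$ is
non-zero. Left multiplications by $s$ and $t$ induce linear maps of this space. Since
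\[
s\star t-t\star s=\frac h{2\pi i},
\]
their commutator is a non-zero multiple of the identity. Taking the trace yields a
contradiction.

Thus $h^N\mathcal M=0$ for some $N$, so each row of $h^NI_r$ lies in
$\mathcal A^m\star\widetilde\Phi$. Discarding the terms of order greater than $N$, we obtain a
solution of \eqref{eq:formal} in a neighborhood of $\omega_0$. Finitely many such neighborhoods
cover $\T^n$. After multiplying the local solutions $\Psi_\alpha$ by powers of $h$, we may assume
that they share the same $N$. Let $\{\chi_\alpha\}$ be a smooth partition of unity subordinate to
the cover. By associativity, the truncation of $\sum_\alpha\chi_\alpha\star\Psi_\alpha$ at order
$N$ satisfies \eqref{eq:formal}.
\end{proof}

We now turn the formal inverse into a lower Riesz bound.

\begin{proof}[Proof of Theorem~\ref{thm:shear}]
If $d\ge2$, choose $u$ and $v$ by applying Lemma~\ref{lem:plane} to the singular set. Then
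$\det T_h=1$ by \eqref{eq:shear}. If $d=1$, the singular set is discrete, and we let $u,v$ be any
basis of $\R^2$.

Keeping the points $w_j$ fixed, define $a^j(h)$ by \eqref{eq:a} with $MT_h$ in place of $M$. Let
$\tw_h$ be the twisted convolution of the form $\Theta+hB$. By \eqref{eq:expF} and Cauchy's
estimates on polydiscs of radius $(1+|\mu|)^{-1}$, each derivative of
\[
\mu\mapsto\langle\rho(-\mu)F,\rho(w_j)1\rangle
=e^{-\pi w_j\cdot\bar\mu-\pi|\mu|^2/2-\pi|w_j|^2/2}F(w_j+\mu)
\]
is $O(e^{-a|\mu|/2})$. Hence each derivative of $a^j_k(h)$ with respect to $h$ decays
exponentially in $k$, uniformly for small $h$. Let $\widetilde\Phi$ be the Taylor series at $h=0$
of the matrix with blocks $\sum_ka^j_k(h)e_kW_k$. Its constant term is the symbol of $F$, so
Lemma~\ref{lem:formal} applies.

Write the resulting $\Psi$ as a row of $r\times r$ blocks $\Psi^j=\sum_k\Psi^j_k(h)e_k$. The
Fourier coefficients $\Psi^j_k(h)$ are polynomials in $h$ of bounded degree, and they decay
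rapidly in $k$. By \eqref{eq:moyal} and \eqref{eq:formal}, for each $m\in\Z^n$,
\[
\sum_{j=1}^J\sum_{k+l=m}e^{\pi ihB(k,l)}a^j_l(h)\,\Psi^j_k(h)W_l
\equiv\delta_{m,0}\,h^NI_r\pmod{h^{N+1}}.
\]
Multiply this on the right by $W_m^*$ and take the normalized trace. By \eqref{eq:W} we have
$W_lW_{k+l}^*=e^{\pi i\Theta(k,l)}W_k^*$. Therefore, with
$b^j_k(h)=r^{-1}\tr(\Psi^j_k(h)W_k^*)$, the sequence
\[
E(h)=\sum_{j=1}^Jb^j(h)\tw_ha^j(h)-h^N\delta_0
\]
has vanishing Taylor coefficients at $h=0$ up to order $N$. Differentiation of the phases in
$\tw_h$ only produces polynomial factors, so $E$ is a smooth function with values in
$\ell^1(\Z^n)$. Hence $\|E(h)\|_1\le C|h|^{N+1}$. For small $h$ and all $c\in\ell^2(\Z^n)$ we obtain
\[
\tfrac12|h|^N\|c\|_2\le\Bigl\|\sum_jb^j(h)\tw_ha^j(h)\tw_hc\Bigr\|_2
\le C\sum_j\|a^j(h)\tw_hc\|_2 .
\]
By \eqref{eq:shear}, the identity \eqref{eq:test} holds with $MT_h$, $a^j(h)$, and $\tw_h$. The
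systems $\G(\rho(w_j)1,MT_h\Z^n)$ are Bessel sequences, so the right-hand side is at most a
constant times $\|\sum_lc_l\rho(MT_hl)F\|$. This is the lower Riesz bound for $h\ne0$. The upper
bound holds by Theorem~\ref{thm:known}(i).
\end{proof}

\section{Density of the frame set}\label{sec:dense}

In this section we combine Theorems~\ref{thm:rot} and~\ref{thm:shear}. The former requires a
lattice over which the Gaussian generates a Riesz sequence. Up to a symplectic change of
variables, such lattices are plentiful. The idea of spreading an open condition along orbits of
the symplectic group was used for packings of tori by Entov and Verbitsky \cite{EV}.

\begin{lemma}\label{lem:moore}
Let $t>1$ be rational. Every non-empty open subset of $\LL_t$ contains a rational lattice $L$ such
that $\G(\varphi,SL)$ is a Riesz sequence for some $S\in\mathrm{Sp}(2d,\R)$.
\end{lemma}

\begin{proof}
Let $\mathcal U$ be the set of $L\in\LL_t$ for which such an $S$ exists. It is invariant under
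$\mathrm{Sp}(2d,\R)$. By Theorem~\ref{thm:known}, it is open and contains $t^{1/n}\Z^n$. Moore's
theorem \cite{Mo} states that every closed non-compact subgroup of $\mathrm{SL}(n,\R)$ acts
ergodically on $\LL_t\cong\mathrm{SL}(n,\R)/\mathrm{SL}(n,\Z)$. Hence $\mathcal U$ has full
measure, and in particular it is dense. Since $t$ is rational and $\mathrm{SL}(n,\Q)$ is dense in
$\mathrm{SL}(n,\R)$, the lattices contained in $\Q^n$ are dense in $\LL_t$. They are rational, and
the lemma follows.
\end{proof}

We can now prove the main result of the paper.

\begin{theorem}\label{thm:main}
Let $g\in L^2(\R^d)$ be non-zero and exponentially localized.
\begin{enumerate}[(i)]
\item The frame set of $g$ is an open and dense subset of $\{\Lambda:\vol\Lambda<1\}$.
\item If $d\ge2$, then for every rational $0<t<1$ the frame set of $g$ meets $\LL_t$ in an open
and dense subset of $\LL_t$.
\end{enumerate}
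\end{theorem}

\begin{proof}
Openness and the inclusion in $\{\vol\Lambda<1\}$ are contained in Theorem~\ref{thm:known}(ii).
Lattices of rational volume are dense. By Theorem~\ref{thm:known}(i), it therefore suffices to
approximate each lattice $L$ as in Lemma~\ref{lem:moore} by lattices $L'$ for which $\G(g,L')$ is
a Riesz sequence, with $\vol L'=\vol L$ when $d\ge2$.

Let $S$ be as in that lemma, and let $U$ be a metaplectic operator for $S$. That is, $U$ is unitary
and $U\pi(\lambda)U^{-1}$ is a unimodular multiple of $\pi(S\lambda)$, see
\cite[Section 9.4]{Gbook}. Then $\G(g,L')$ is a Riesz sequence if and only if $\G(Ug,SL')$ is one.
The function $Ug$ is exponentially localized. Indeed, the reproducing formula gives
\[
|\langle Ug,\pi(S\lambda)\varphi\rangle|
\le\int_{\R^{2d}}|\langle g,\pi(\mu)\varphi\rangle|\,
|\langle\varphi,\pi(\lambda-\mu)U^{-1}\varphi\rangle|\,d\mu,
\]
and the second factor has Gaussian decay in $\lambda-\mu$. The lattice $SL$ is again rational.
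Replacing $(g,L)$ by $(Ug,SL)$, we may assume that $\G(\varphi,L)$ is a Riesz sequence.

Let $F$ be the Bargmann transform of $g$, and write $L=M\Z^n$. By Theorem~\ref{thm:rot} there is
$z\in\partial\D$, as close to $1$ as we wish, with $\dim V_z\le n-2$. By Theorem~\ref{thm:shear}
applied to $F_z$, the system $\G(F_z,MT_h\Z^n)$ is a Riesz sequence for all small $h\ne0$. By
\eqref{eq:rot}, so is $\G(F,L')$ for $L'=zMT_h\Z^n$. This lattice is as close to $L$ as we wish,
and it has the same volume as $L$ if $d\ge2$.
\end{proof}

Recall that a lattice $\Lambda\subset\C^d$ is a set of sampling for the Fock space precisely when
$\G(\varphi,\Lambda)$ is a frame, and a set of interpolation precisely when $\G(\varphi,\Lambda)$
is a Riesz sequence. Theorem~\ref{thm:main}, duality, and the Baire category theorem give the
following corollary.

\begin{corollary}
\begin{enumerate}[(i)]
\item Outside a closed nowhere dense set, a lattice $\Lambda\subset\C^d$ is a set of sampling for
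the Fock space if and only if $\vol\Lambda<1$, and it is a set of interpolation if and only if
$\vol\Lambda>1$.
\item Let $d\ge2$, and let $0<t<1$ be rational. Given countably many non-zero exponentially
localized windows, for instance all Hermite functions, the lattices over which each of them
generates a Gabor frame form a dense $G_\delta$ subset of $\LL_t$.
\end{enumerate}
\end{corollary}

\begin{remark}
Theorem~\ref{thm:main}(ii) fails for $d=1$. Every planar lattice is a symplectic image of a
rectangular one, and metaplectic operators preserve parity. Hence, by \cite{LN}, the frame set of
an odd window misses $\LL_{1/2}$. For $d\ge2$ the exceptional set in Theorem~\ref{thm:main}(i) is
non-empty for every window, by \cite{DLT}.
\end{remark}

\begin{remark}
Our proof gives no control of the admissible range of $h$ in Theorem~\ref{thm:shear}. For this
reason it does not show that the frame set has full measure, which is the sense in which the
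question of \cite{LW} is posed. Nor does it show that Theorem~\ref{thm:main}(ii) holds for every
irrational $t$. It also does not cover arbitrary Schwartz windows, whose symbols need not be
analytic.
\end{remark}

\end{document}
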